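\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Infinite cycles above spectral dimension two]{Infinite cycles in the random stirring model \\ on graphs of spectral dimension greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the random stirring model has infinite cycles at all high times on every bounded-degree graph whose heat kernel is at most $Kt^{-d/2}$ for some $d>2$. The argument also applies with T\'oth's cycle weight, so that the spin-$1/2$ quantum Heisenberg ferromagnet on any such graph is magnetized at low temperature. No symmetry or volume regularity is assumed, and long-range rates are allowed.
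\end{abstract}

\maketitle

\section{Introduction}

Long cycles in a spatial random permutation signal order in a quantum system. Feynman \cite{feynman} proposed this picture for liquid helium. T\'oth \cite{toth} gave an exact version for the Heisenberg ferromagnet, in which the permutation is a product of random transpositions along the edges of a graph.

When the particles do not interact, a cycle is a random walk that returns to its starting point after a whole number of periods. The heat kernel then decides whether long cycles occur, and the critical dimension is two. T\'oth conjectured that random transpositions on $\Z^d$ obey the same rule. Infinite cycles have since been found on trees and on lattices, by arguments adapted to each geometry.

It is natural to ask whether the decay of the heat kernel is by itself enough to produce infinite cycles in the interacting model. We show here that it is.

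\subsection{Main results}

Let $V$ be a countable set, with symmetric rates $c_{xy}\ge0$ on pairs of distinct vertices. We choose the unit of time so that $c_x=\sum_yc_{xy}\le1$ for all $x$. In the random stirring model, each pair $\{x,y\}$ is transposed at the times of an independent Poisson process of rate $c_{xy}$. We write $\sigma_T$ for the permutation of $V$ reached at time $T$.

Let $\Delta f(x)=\sum_yc_{xy}(f(y)-f(x))$, and let $p_t=e^{t\Delta}$ be the heat kernel. We assume that, for some $K<\infty$, $d>2$ and $\alpha\in(0,1)$,
\begin{align}
 p_t(x,x)&\le Kt^{-d/2} &&\text{for all $x\in V$ and $t>0$,}\label{eqheat}\\
 \textstyle\sum_y c_{xy}^{\alpha}&\le K &&\text{for all $x\in V$.}\label{eqtail}
\end{align}
The second condition is automatic on a graph of bounded degree.

\begin{theorem}\label{thmone}
Assume \eqref{eqheat} and \eqref{eqtail}, and let $\epsilon>0$. There exists $T_0=T_0(K,d,\alpha,\epsilon)$ such that, if $T\ge T_0$, then $\sigma_T$ has infinite cycles almost surely, and
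$$
 \PR\big(\text{$x$ lies on a finite cycle of $\sigma_T$}\big)\le T^{-d/2+\epsilon}\qquad\text{for every $x\in V$.}
$$
\end{theorem}

The exponent $d/2$ cannot be improved, since $x$ is a fixed point with probability $p_T(x,x)$.

Our second result concerns the ferromagnet. For finite $\Lambda\subseteq V$, put $c_{x\partial}=\sum_{y\notin\Lambda}c_{xy}$. With the spins outside $\Lambda$ frozen upwards, the spin-$1/2$ Hamiltonian is
$$
 H_\Lambda=-2\sum_{\{x,y\}\subseteq\Lambda}c_{xy}\,\mathbf S_x\cdot\mathbf S_y-\sum_{x\in\Lambda}c_{x\partial}\,S^3_x .
$$
The parameter $T$ is now the \emph{inverse} temperature.

\begin{theorem}\label{thmtwo}
With the same hypotheses and the same $T_0$, if $T\ge T_0$, then, for every finite $\Lambda$ and every $x\in\Lambda$,
$$
 \frac{\operatorname{Tr}S_x^3e^{-TH_\Lambda}}{\operatorname{Tr}e^{-TH_\Lambda}}\ \ge\ \frac12\Big(1-T^{-d/2+\epsilon}\Big).
$$
\end{theorem}

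Condition \eqref{eqheat} is equivalent to a Nash inequality; see \cite{coulhon,woess}. It holds on each bounded-degree graph that satisfies an isoperimetric inequality of dimension greater than two. The theorems thus apply to all bounded-degree graphs that are non-amenable, or transient and transitive, or roughly isometric to $\Z^3$, with arbitrary edge rates bounded away from zero. They also apply to rates comparable to $|x-y|^{-k-s}$ on $\Z^k$ with $0<s<\min\{k,2\}$.

\subsection{Literature on the random stirring model}

The model is due to Harris \cite{harris}, and Schramm \cite{schramm} described its long cycles on the complete graph. Angel \cite{angel} found infinite cycles on regular trees of degree at least five, for an interval of times. Hammond \cite{hammond} found them at all high times on any bounded-degree tree in which each vertex has two or more offspring. Such trees are non-amenable, so Theorem~\ref{thmone} contains this statement. Elboim and Sly \cite{elboimsly} treated $\Z^d$ for $d\ge5$.

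The closest works are two recent preprints. In \cite{openai}, the nearest-neighbour ferromagnet on $\Z^d$, $d\ge3$, is shown to be magnetized at low temperature, for every spin. Klippel \cite{klippel} adapts the method to prove T\'oth's conjecture on $\Z^d$, $d\ge3$. He also obtains the asymptotics of the density of finite cycles and a Poisson--Dirichlet law on tori, neither of which we recover. Both proofs expose the loops that avoid a set of ``pins'', and use the geometry of the lattice to route flows around these loops.

From these works we take the use of pins, the idea of inducting from many pins to few, and a negative correlation inequality, Lemma~\ref{lemnc}. We do not expose any loops. Instead we show that removing a pin acts on a \emph{deterministic} electrical network almost as a star--mesh transformation does. This is in the spirit of the network reduction in \cite{clr} and of approximate Gaussian elimination \cite{ks}. For Bernoulli percolation, general random walk criteria for a phase transition are proved in \cite{dgrsy,est}.

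\subsection{The cyclic-time random walk}\label{secctrw}

We adopt the vocabulary of \cite{angel,hammond}. Fix a finite set $\Lambda\subseteq V$ and $T\ge4$. A \emph{point} is an element $(x,s)$ of $\Lambda\times(\R/T\Z)$; it has \emph{height} $s$ and lies on the \emph{pole} at $x$. Above each pair $\{x,y\}\subseteq\Lambda$, place \emph{bars} at rate $c_{xy}$. A bar at height $s$ has \emph{joints} $(x,s)$ and $(y,s)$. The \emph{meander} from a point moves upwards at unit speed. Whenever it arrives at a joint, it crosses the bar and continues upwards. Its projection to $\Lambda$ is the cyclic-time random walk, and its orbits are called \emph{loops}.

We add two kinds of marks, neither of which deflects the meander. \emph{Exits} fall on the pole at $x$ at rate $c_{x\partial}$; they represent the bars that leave $\Lambda$. Next, put $h=T/\lceil T\rceil\in[1/2,1]$, and let $\X=\Lambda\times(h\Z/T\Z)$ be the \emph{grid}. Given $\rho\in[0,1]^\X$, each $v\in\X$ is a \emph{pin} with probability $\rho_v$. All these choices are independent.

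A \emph{stop} is a pin or an exit. A loop is \emph{free} if it contains no stop, and $\ell\le|\Lambda|$ denotes the number of free loops. For $\theta\in\{1,2\}$, let $\PR_\rho$ be the above law, reweighted by $\theta^\ell$ and normalized. Both theorems follow from the next result, in which there are no pins.

\begin{proposition}\label{propone}
Assume \eqref{eqheat} and \eqref{eqtail}, and let $\epsilon>0$. There exists $T_0(K,d,\alpha,\epsilon)$ such that, for $T\ge T_0$, $\theta\in\{1,2\}$, every finite $\Lambda$ and every $x\in\Lambda$,
$$
 \PR_0\big(\text{the loop through $(x,0)$ is free}\big)\le T^{-d/2+\epsilon}.
$$
\end{proposition}

Section~\ref{secproofs} contains the proofs, apart from that of the negative correlation inequality, which is in Appendix~\ref{appnc}.

\subsection{The critical dimension and the sharp transition conjecture}

The threshold two cannot be lowered in either theorem. Theorem~\ref{thmtwo} fails on $\Z^2$ by the Mermin--Wagner theorem \cite{mw}. For Theorem~\ref{thmone}, consider the canopy tree. It has one end, so all cycles are finite at every time. Its balls grow exponentially, so each finite set $A$ has lowest Dirichlet eigenvalue at least a constant times $(|A|\log 2|A|)^{-1}$. By \cite{coulhon}, it therefore satisfies the bound in \eqref{eqheat} for every $d<2$.

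We do not treat graphs on the border between recurrence and transience, and in particular we do not address the planar half of T\'oth's conjecture. Nor do we show that the times at which infinite cycles occur form a half-line. This was conjectured in \cite{angel}, and proved for regular trees of high degree in \cite{hammondtwo}.

\section{Proofs}\label{secproofs}

The constants $C$, $C_i$ and $c_i$ are positive and depend only on $K$, $d$ and $\alpha$. The parameter $\eta\in(0,1/4]$ is small in terms of these, and $T$ is high in terms of these and $\eta$. Nothing depends on $\Lambda$. We set
$$
 n=T^{1-\eta}.
$$

\subsection{Preliminaries}

For a point $z$, let $z^+$ be the first stop that the meander from $z$ reaches at a positive time. We record every exit as $\partial$, and put $z^+=\dagger$ if there is no such stop. The path from $z$ to $z^+$ is the \emph{strand} from $z$. Reversing time defines $z^-$ and the backward strand. Let $F(z,z')=F_\rho(z,z')$ be the $\PR_\rho$-probability that the strand from $z$ reaches $z'$ at a positive time.

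For any point $v$, write $\PR^v=\PR^v_\rho$ for the model in which $v$ is declared to be a pin. Turning $k$ points into pins lowers $\ell$ by at most $k$. It therefore changes the law of the other variables by a density lying in $[2^{-k},2^k]$.

\begin{definition}
The return parameter of $\rho$ is
$$
 \delta(\rho)=\sup\Big\{e^{-r/n}F_\rho\big((x,s),(y,s-r)\big):\ x,y\in\Lambda,\ s\in\R/T\Z,\ 0\le r\le T/2\Big\}.
$$
\end{definition}

We will argue by continuity in $\rho$. Until Subsection~\ref{secmain}, we fix $\rho_*\in(0,1]$, call the elements of $[\rho_*,1]^\X$ \emph{admissible}, consider only these, and suppose that
\begin{equation}\label{eqboot}
 \delta(\rho)\le1/n\qquad\text{for all admissible $\rho$.}
\end{equation}
In particular,
\begin{equation}\label{eqback}
 F\big((x,s),(y,s-r)\big)\le3/n\qquad\text{for $0\le r\le n$.}
\end{equation}

A \emph{switching network} has finitely many sources, targets and switches. A switch has two inputs and two outputs, and joins them in parallel or crosswise, independently of the other switches and with its own probabilities. A fixed bijection wires the sources and outputs to the targets and inputs. Each source $a$ then leads to a target $\sigma(a)$, and the unused wires form closed loops. We reweight by a factor of $\theta$ for each closed loop.

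\begin{lemma}[\cite{klippel} for $\theta=1$, \cite{openai} for $\theta=2$]\label{lemnc}
For distinct sources $a,b$ and any real function $w$ of the targets,
$\Cov\big(w(\sigma a),w(\sigma b)\big)\le0$.
\end{lemma}

Our model is a limit of switching networks. Replace the Poisson processes by Bernoulli variables on a fine mesh. A potential bar is then a switch. A potential stop $u$ is a switch between its pole and an extra wire, whose source and target are both called $u$. Thus $\sigma(u)$ is the next stop if $u$ is a stop, and $\sigma(u)=u$ otherwise. The closed loops are the free loops. Since $\ell\le|\Lambda|$, the weights pass to the limit.

To \emph{cut} at a finite set $Z$ of points is to stop strands also on arrival at $Z$. For $z\in Z$, we write $z^\circ$ for the end of the cut strand from $z$. It does not depend on whether there is a bar with both joints in $Z$.

\begin{lemma}\label{lemtwo}
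Cut at a set $Z$ of at most three points. Under $\PR_\rho$ or $\PR^v_\rho$, for distinct $z,w\in Z$ and non-negative functions $A,B$,
$$
 \E\big[A(z^\circ)B(w^\circ)\big]\le C\Big(\E A(z^\circ)\,\E B(w^\circ)+\E B(z^\circ)\,\E A(w^\circ)\Big).
$$
For $\theta=1$, this remains true conditionally on the configuration in a fixed region.
\end{lemma}

\noindent{\bf Proof.}
At the cost of a bounded factor, we may turn the points of $Z$ into pins. Write $A_z=\E A(z^\circ)$, and so on. For $t>0$, Lemma~\ref{lemnc} applied to $A+tB$ gives
$$
 t\,\E\big[A(z^\circ)B(w^\circ)\big]\le(A_z+tB_z)(A_w+tB_w).
$$
Dividing by $t$ and optimizing yields the bound $2(A_zB_w+B_zA_w)$. The conditioning merely fixes some of the switches. \qed

\medskip

The next lemma says that a strand follows the heat equation for times of order $n$.

\begin{lemma}\label{lemheat}
Let $v$ be a point, and let $H\ge0$ be a function on $\X\cup\{v,\partial,\dagger\}$ with $H(\dagger)=0$. Put $u(z)=\E^vH(z^+)$, and $u(y,s)=H(\partial)$ for $y\notin\Lambda$. Away from the heights of the grid and of $v$, $u$ is locally Lipschitz in $s$, and, for $x\in\Lambda$,
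$$
 \big|\partial_su+\Delta u\big|(x,s)\le\frac{C_0}{n}\Big(u(x,s)+\sum_yc_{xy}u(y,s)\Big).
$$
\end{lemma}

\noindent{\bf Proof.}
Between these heights, $s\mapsto H((x,s)^+)$ changes only at bars and exits on the pole at $x$. By the Mecke formula, $-\partial_su(x,s)$ is found by inserting such a mark at $w=(x,s)$, multiplying the resulting decrease by the factor by which $\theta^\ell$ changes, taking the mean, and summing against the rates.

Consider a bar with joints $w$ and $w'=(y,s)$, and cut at $\{w,w'\}$, setting $H=0$ on this set. Let $B$ be the event that $w^\circ$ or $w'^\circ$ lies in $\{w,w'\}$. Off $B$, the bar does not change $\ell$, and the decrease equals $H(w'^+)-H(w^+)$, evaluated without the bar. On $B$, all the values of $H$ involved, with or without the bar, are at most $H(w^\circ)+H(w'^\circ)$. Moreover $H(w^\circ)\mathbf 1_B$ vanishes unless $w'^\circ\in\{w,w'\}$, and symmetrically. Lemma~\ref{lemtwo} and \eqref{eqback} give
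$$
 \E^v\big[(H(w^\circ)+H(w'^\circ))\mathbf 1_B\big]\le Cn^{-1}\big(u(w)+u(w')\big).
$$
The bar thus contributes $u(w')-u(w)$, up to an error of this size.

An exit at $w$ contributes $H(\partial)-H(w^+)$, unless $w$ is on a free loop, when it contributes zero. The mean error is at most $Cn^{-1}H(\partial)$. \qed

\begin{lemma}\label{lemmove}
Let $\nu=1+C_0/n$ and $0<t\le2n$. If the height of $v$ is not in $(s,s+t]$, then
\begin{equation}\label{eqmove}
 F\big((x,s),v\big)\le C\sum_{y\in\Lambda}p_{\nu t}(x,y)\,F\big((y,s+t),v\big).
\end{equation}
Furthermore,
\begin{equation}\label{eqdirect}
 F\big((x,s),(y,s+t)\big)\le C\big(p_{\nu t}(x,y)+\delta(\rho)\big).
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
Take $H=\mathbf 1_v$, so that $u$ is within a factor of two of $F(\cdot,v)$. Lemma~\ref{lemheat} gives $-\partial_su\le\nu\Delta u+2C_0u/n$. At each point $(y,r)\ne v$ we have $u(y,r-)\le u(y,r)$, since a pin there can only stop the strand. Integrating proves \eqref{eqmove}. For \eqref{eqdirect}, take $v=(y,s+t)$. Just below the height of $v$, $u$ is at most one on the pole at $y$, and at most $2\delta(\rho)$ on the other poles. \qed

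\subsection{The network of pins}

Here is the plan. The mean number of strands between two pins defines a network on $\X$. Where every grid point is a pin, this network conducts at least as well as the graph, up to a constant. We will show that halving the probabilities $\rho_v$ raises resistances by a factor of at most $1+O(\eta)$. For a given set $A$, only polynomially many pins matter, so the total loss is $|A|^{O(\eta)}$. This is affordable because $d>2$. Finally, a return probability of order $1/n$ would persist, by Lemma~\ref{lemmove}, over a region so large that the resistance bound would fail. This improves \eqref{eqboot}.

For $u,v\in\X$, let
$$
 \pi_u=\PR_\rho(u\text{ is a pin}),\qquad q(u,v)=\PR_\rho(u\text{ is a pin},\ u^+=v).
$$
Define $q(u,\partial)$ likewise, and let $q(\partial,v)=\PR_\rho(v\text{ is a pin},\ v^-=\partial)$. The row and column sums of $q$ at $u$ both equal $\pi_u$. Extend functions on $\X$ by zero at $\partial$, and set
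$$
 Lf(u)=\sum_{v\in\X\cup\{\partial\}}q(u,v)\big(f(u)-f(v)\big),\qquad Q(g,f)=\langle g,Lf\rangle .
$$
The operator $L$ need not be symmetric, but
\begin{equation}\label{eqform}
 Q(f,f)=\frac12\sum_{u,v\in\X\cup\{\partial\}}q(u,v)\big(f(u)-f(v)\big)^2 .
\end{equation}
By \eqref{eqheat}, each component of $\Lambda$ has a vertex with $c_{x\partial}>0$. The chain with transition probabilities $q(u,v)/\pi_u$ is therefore absorbed at $\partial$, and, as matrices on $\X$,
\begin{equation}\label{eqneumann}
 L^{-1}=\pi^{-1}+\pi^{-1}q\pi^{-1}+\pi^{-1}q\pi^{-1}q\pi^{-1}+\cdots .
\end{equation}

\begin{definition}
The resistance of $A\subseteq\X$ is $R_\rho(A)=\langle\mathbf 1_A,L^{-1}\mathbf 1_A\rangle$.
\end{definition}

If $f=L^{-1}\mathbf 1_A$ and $g=(L^*)^{-1}\mathbf 1_A$, then $R_\rho(A)=Q(f,f)=Q(g,g)\ge|A|$. Both functions are non-negative and attain their maxima on $A$, so that
\begin{equation}\label{eqmax}
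 0\le f,g\le R_\rho(A).
\end{equation}

\subsection{Removing a pin}

\begin{lemma}\label{lempin}
Let $v\in\X$, and let $f,g$ be real functions on $\X$. Put $\xi^+=f(v^+)-f(v)$ and $\xi^-=g(v^-)-g(v)$. Then, with norms taken in $L^2(\PR^v)$,
$$
 \Big|\rho_v\frac{\partial Q(g,f)}{\partial\rho_v}-\pi_v\,\E^v\xi^-\,\E^v\xi^+\Big|\le\eta\,\pi_v\,\|\xi^-\|\,\|\xi^+\| .
$$
\end{lemma}

\noindent{\bf Proof.}
All means in this proof are under $\PR^v$. Let $I=\mathbf 1\{v^+=v\}$ and $k=1+(\theta-1)\E I$. By \eqref{eqboot}, $\E I\le1/n$. Removing the pin $v$ raises $\ell$ by $I$, whence
\begin{equation}\label{eqpi}
 \pi_v=\frac{\rho_v}{\rho_v+(1-\rho_v)k}\in\Big[\frac{\rho_v}{1+1/n},\,\rho_v\Big].
\end{equation}
The form $Q(g,f)$ is the $\PR_\rho$-mean of $W=\sum_{\text{pins }u}g(u)(f(u)-f(u^+))$, and removing $v$ lowers $W$ by exactly $\xi^-\xi^+$. Thus $Q=\pi_vQ^1+(1-\pi_v)Q^0$, where
$$
 Q^1=\E W,\qquad Q^0=k^{-1}\E\big[\theta^I(W-\xi^-\xi^+)\big].
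$$
Since $\xi^\pm=0$ when $I=1$, differentiation gives
$$
 \rho_v\frac{\partial Q(g,f)}{\partial\rho_v}=\frac{\pi_v\big(\E\xi^-\,\E\xi^++X\big)}{\rho_v+(1-\rho_v)k},\qquad X=\Cov(\xi^-,\xi^+)-(\theta-1)\Cov(I,W).
$$
It is enough to prove that
\begin{equation}\label{eqx}
 |X|\le\tfrac12\eta\,\|\xi^-\|\,\|\xi^+\| .
\end{equation}

\smallskip
\noindent{\em The case $\theta=2$.}
We work in an approximating switching network. There $\sigma$ permutes the potential stops, and $W=\sum_ug(u)(f(u)-f(\sigma u))$, the sum running over all of them. This expression is unchanged if constants are added to $f$ and $g$, so we may take $f(v)=g(v)=0$. For $u\ne v$, the symmetric form
$$
 K_u(w,w')=-\tfrac12\Big(\Cov\big(w(\sigma u),w'(\sigma v)\big)+\Cov\big(w'(\sigma u),w(\sigma v)\big)\Big)
$$
is positive semi-definite, by Lemma~\ref{lemnc}. Since $\xi^-=\sum_{u\ne v}g(u)\mathbf 1_v(\sigma u)$, $\xi^+=f(\sigma v)$ and $I=\mathbf 1_v(\sigma v)$, the two covariances in $X$ combine to give
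$$
 X=-2\sum_{u\ne v}g(u)\,K_u(\mathbf 1_v,f).
$$
Now $K_u(\mathbf 1_v,\mathbf 1_v)=\PR(\sigma u=v)\,\E I$, because $\sigma$ is injective. Also $\sum_{u\ne v}K_u(f,f)=\Var\xi^+$, because $\sum_uf(\sigma u)$ is deterministic. Two applications of the Cauchy--Schwarz inequality give $|X|\le2n^{-1/2}\|\xi^-\|\|\xi^+\|$.

\smallskip
\noindent{\em The case $\theta=1$.}
Here the second covariance is absent. We will instead resample the start of the strand from $v$, and so replace $\xi^+$ by an average over many negatively correlated strands.

Shift heights so that $v=(x,0)$, and subtract a constant from $f$ on $\X\cup\{\partial\}$ so that $f(v)=0$. Then set $f=0$ at $\dagger$ and at cut points. Write
$$
 \xi(z)=f(z^+),\qquad\xi^\circ(z)=f(z^\circ),\qquad m(z)=\E\,\xi(z)^2\ge\E\,\xi^\circ(z)^2 .
$$
With $Y=\xi^--\E\xi^-$, we have $X=\E[Y\xi(v)]$ and $\|\xi^+\|^2=m(v)$. Let $\tau$ and $J$ be high, $\tau$ not being a grid height. Constants $C'$ may depend on them.

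\smallskip
{\em Step 1: resampling.}
Let $\omega$ have law $\PR^v$, and let $\gamma$ be an independent random walk from $x$ with rates $c_{xy}$, viewed as a path of points $(\gamma_s,s)$. It \emph{dies} on jumping out of $\Lambda$, and with probability $\rho_u$ on reaching a grid point $u$. We stop it at the first time $\zeta$ among its death, time $\tau$, and its $J$-th jump. Let $z_*$ be its last point above $\Lambda$.

Form $\hat\omega$ from $\omega$ by deleting the bars and stops that touch $\gamma$ after time zero, inserting a bar at each jump of $\gamma$ within $\Lambda$, and inserting the appropriate stop at $z_*$ if $\gamma$ dies. During its first period a meander is a random walk, and reveals nothing about the configuration away from its path (compare \cite[Lemma 2.1]{hammond}). Hence $\hat\omega$ has law $\PR^v$, and its strand from $v$ begins with $\gamma$.

Let $\hat Y$ and $\hat\xi$ be the values of $Y$ and $\xi(v)$ in $\hat\omega$. Let $\xi_*$ be the value of $\xi(z_*)$ in $\omega$ if $\gamma$ survives, and let $\xi_*=\hat\xi$ if it dies.

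A \emph{contact} is a deleted or an inserted bar. We name its joints $w$ and $w'$, where $w$ is the one at which $\gamma$ arrives. Define a measure $\mu$ on pairs of points by
$$
 \int\Psi\dd\mu=\int_0^\zeta\sum_{y\in\Lambda}c_{\gamma_sy}\,\Psi\big((\gamma_s,s),(y,s)\big)\dd s .
$$
Given $\hat\omega$, the deleted bars are Poisson with intensity $\mu$. The inserted bars have compensator $\mu$. Given $\gamma$, the mean number of contacts is at most $\tau+J$.

A strand of $\omega$ can join $\gamma$ only by arriving at the joint $w'$ of a contact. It can leave $\gamma$ only from a joint of a contact or from $z_*$. Let $E_1$ be the event that $\gamma$ survives and the strand of $\omega$ from $z_*$ arrives at the joint $w'$ of some contact. Let $E_2$ be the event that the backward strand of $\omega$ from $v$ contains $z_*$ or a joint of a contact. Off $E=E_1\cup E_2$, we have $\hat Y=Y$ and $\hat\xi=\xi_*$. Therefore
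\begin{equation}\label{eqsplit}
 |X|\le\big|\E[Y\xi_*]\big|+\|Y\|\Big(\|\xi_*\mathbf 1_E\|+\|\hat\xi\,\mathbf 1_E\|\Big).
\end{equation}

\smallskip
{\em Step 2: second moments along $\gamma$.}
At a grid point $u=(y,s)\ne v$, let $m_0$ be the mean of $\xi(u)^2$ given that $u$ is not a pin. Then $m(y,s-)=\rho_uf(u)^2+(1-\rho_u)m_0$ and $m(u)\le m_0+\rho_uf(u)^2$. Thus $m(y,s-)\ge(1-\rho_u)m(u)$. With Lemma~\ref{lemheat} for $H=f^2$, this shows that
$$
 (1-C_0/n)^{\#\{\text{jumps by time }s\}}\,e^{-C_0s/n}\,m(\gamma_s,s)\,\mathbf 1\{\text{$\gamma$ is alive at time $s$}\}
$$
is a supermartingale. For high $T$ the first two factors have product at least $1/2$ up to time $\zeta$. Stopping at $\zeta$, at fixed times and at the times of the first $J$ jumps, we obtain
\begin{equation}\label{eqmoments}
 \E\big[m(z_*);\,\gamma\text{ survives}\big]\le2m(v),\qquad\E\sum_{\text{contacts}}\big(m(w)+m(w')\big)\le C'm(v).
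\end{equation}

\smallskip
{\em Step 3: the main term.}
If $\gamma$ dies, then $\xi_*$ is determined by $\gamma$, so this case contributes nothing to $\E[Y\xi_*]$. The case that $\gamma$ survives and is stopped by its $J$-th jump has probability at most $\tau/J$. By \eqref{eqmoments}, it contributes at most $\|Y\|(2m(v)\tau/J)^{1/2}$.

What remains is $\E\big[Y\sum_z\lambda(z)\xi(z)\big]$, where $z$ ranges over the points of height $\tau$, and
$$
 \lambda(z)\le K\tau^{-d/2},\qquad\sum_z\lambda(z)\le1,\qquad\sum_z\lambda(z)m(z)\le2m(v).
$$
Cut at two such points $z$ and $z'$. Then $\Cov(\xi^\circ(z),\xi^\circ(z'))\le0$ by Lemma~\ref{lemnc}. The difference $\xi(z)-\xi^\circ(z)=\mathbf 1\{z^\circ=z'\}\,\xi^\circ(z')$ has second moment at most $Cn^{-1}(m(z)+m(z'))$, by Lemma~\ref{lemtwo} and \eqref{eqback}. Hence $\Cov(\xi(z),\xi(z'))\le Cn^{-1/2}(m(z)+m(z'))$. Bounding the variance of $\sum_z\lambda(z)\xi(z)$ accordingly, we find that
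\begin{equation}\label{eqmainterm}
 \big|\E[Y\xi_*]\big|\le C\Big(\tau^{-d/4}+n^{-1/4}+(\tau/J)^{1/2}\Big)\|Y\|\,m(v)^{1/2}.
\end{equation}

\smallskip
{\em Step 4: the error in $\omega$.}
On $E_2$, a strand runs from $z_*$, or from a joint of a contact, to $v$ without using any contact. By the Mecke formula and \eqref{eqback}, $\PR(E_2\mid\gamma)\le C'/n$. The event that $\gamma$ dies therefore contributes at most $C'm(v)/n$ to each of $\|\xi_*\mathbf 1_E\|^2$ and $\|\hat\xi\,\mathbf 1_E\|^2$.

Suppose that $\gamma$ survives. For each contact, cut $\omega$ at $\{z_*,w,w'\}$. Then
$$
 \xi_*^2\mathbf 1_E\le\sum_{\text{contacts}}\Big(\mathbf 1\{z_*^\circ=w'\}\big(\xi^\circ(w)^2+\xi^\circ(w')^2\big)+\mathbf 1\big\{v\in\{w^\circ,w'^\circ\}\big\}\,\xi^\circ(z_*)^2\Big).
$$
Indeed, on $E_1$ we use the first contact that the strand from $z_*$ reaches. On $E_2\setminus E_1$ we use the first contact met by the backward strand from $v$; if that strand meets $z_*$ first, then $\xi_*=f(v)=0$.

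Condition on $\gamma$, and apply the Mecke formula and Lemma~\ref{lemtwo}. The probabilities that arise are those of passing from $z_*$, $w$ or $w'$ to $w'$ or $v$, and \eqref{eqback} bounds each of them. So each summand has mean at most $Cn^{-1}(m(z_*)+m(w)+m(w'))$. By \eqref{eqmoments},
\begin{equation}\label{eqerrone}
 \|\xi_*\mathbf 1_E\|^2\le C'm(v)/n .
\end{equation}

\smallskip
{\em Step 5: the error in $\hat\omega$.}
Now cut $\hat\omega$ at $\{w,w'\}$, and put
$$
 \Psi(w,w')=\big(\xi^\circ(w)^2+\xi^\circ(w')^2\big)\,\mathbf 1\big\{\text{$w^\circ$ or $w'^\circ$ lies in $\{w',v\}$}\big\}.
$$
Suppose that $\gamma$ survives, $E$ occurs and $\hat\xi\ne0$. For the contact selected in Step~4 the indicator equals one, because the relevant strands of $\omega$ and $\hat\omega$ agree until they reach it. Also $\hat\xi\in\{\xi^\circ(w),\xi^\circ(w')\}$, since the strand from $v$ passes through the cut. So $\hat\xi^2$ is at most the sum of $\Psi$ over contacts. As $\Psi(w,w')$ does not depend on the bar at $(w,w')$, the Mecke formula shows that this sum has mean $2\E\int\Psi\dd\mu$.

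Condition on $\gamma$ up to the height $s$ of $w$. Then $\hat\omega$ has the law of $\omega$ modified along this initial path. If the strand from $w$ or $w'$ ends in $\{w',v\}$, then the corresponding strand of $\omega$ reaches $w'$, or $v$, or a joint of an earlier contact. By \eqref{eqback}, this has conditional probability at most $C'/n$. The conditional form of Lemma~\ref{lemtwo} gives
$$
 \E\int\Psi\dd\mu\le\frac{C'}{n}\,\E\int\big(\xi^\circ(w)^2+\xi^\circ(w')^2\big)\dd\mu .
$$
Where $\gamma$ does not jump, $\xi^\circ(w)\in\{0,\hat\xi\}$. So the first term in the last integral contributes at most $\tau m(v)$. By the Mecke formula, the second contributes the mean of the sum of $\xi^\circ(w')^2$ over the inserted bars. At these, $\xi^\circ(w')\in\{0,\hat\xi\}$, so this mean is at most $Jm(v)$. Thus
\begin{equation}\label{eqerrtwo}
 \|\hat\xi\,\mathbf 1_E\|^2\le C'm(v)/n .
\end{equation}
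Insert \eqref{eqmainterm}, \eqref{eqerrone} and \eqref{eqerrtwo} into \eqref{eqsplit}. Choosing $\tau$ high, then $J$, and then $T$, proves \eqref{eqx}. (Moving $\tau$ by less than one keeps it off the grid.) \qed

\begin{lemma}\label{lemthin}
Let $\rho(s)$ be a smooth path of admissible vectors with $0\le-\dot\rho_v\le\rho_v$ for all $v$, and let $R=R_{\rho(s)}(A)$. Then
$$
 \dot R\le\sum_{v\in A}\frac{-\dot\rho_v}{\rho_v\pi_v}+\eta\min\Big\{2R,\ R^2\sum_v|\dot\rho_v|\Big\}.
$$
\end{lemma}

\noindent{\bf Proof.}
Take $f=L^{-1}\mathbf 1_A$ and $g=(L^*)^{-1}\mathbf 1_A$. Then $\dot R=-\sum_v\dot\rho_v\,\partial_{\rho_v}Q(g,f)$, with $f$ and $g$ held fixed. Moreover $\pi_v\E^v\xi^+=-Lf(v)$ and $\pi_v\E^v\xi^-=-L^*g(v)$, and both equal $-\mathbf 1_A(v)$. Now apply Lemma~\ref{lempin}. By \eqref{eqform} and the Cauchy--Schwarz inequality, $\sum_v\pi_v\|\xi^-\|\|\xi^+\|\le2R$. Alternatively, $|\xi^\pm|\le R$ by \eqref{eqmax}, and $\pi_v\le\rho_v$. \qed

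\subsection{Limiting the loss from many removals}

Let $G=\int_0^\infty p_t\dd t$. For $A\subseteq\X$, let $\GG(A)$ be the sum of $G(x,y)$ over ordered pairs $(x,s),(y,s)\in A$ of equal height. Put $\beta=1/2-1/d>0$. Since $p_t(x,y)\le\min\{1,Kt^{-d/2}\}$, and the rows of $p_t$ sum to one,
\begin{equation}\label{eqgreen}
 |A|\le\GG(A)\le C|A|^{2-2\beta},\qquad\|G(x,\cdot)\|_{1/\beta}\le C .
\end{equation}

\begin{lemma}\label{lemres}
If $\rho$ is admissible and equals one on $A$, then
$R_\rho(A)\le C|A|^{C_1\eta}\,\GG(A)$.
\end{lemma}

\noindent{\bf Proof.}
Let $M$ be the supremum of $R_\rho(A)/|A|^{2-\beta}$ over all such $\rho$ and non-empty $A$. By compactness, $1\le M<\infty$. We will prove that
\begin{equation}\label{eqself}
 R_\rho(A)\le C\,(M|A|)^{C_1\eta}\,\GG(A).
\end{equation}
If $C_1\eta\le\beta$, then \eqref{eqgreen} gives $M\le CM^{1/2}$. So $M\le C$, and the lemma follows.

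\smallskip
{\em Choosing the pins that matter.}
At each grid height, let $\phi$ solve $-\Delta\phi=\mathbf 1_A$ on $\Lambda$, with $\phi=0$ outside $\Lambda$. Then $\phi\ge1$ on $A$, and $\|\phi\|_\infty\le\|\phi\|_{1/\beta}\le C|A|$. Define $t\le1$, $U\subseteq\X$ and $\lambda>0$ by
$$
 M^{1/2}|A|\,t^{\beta/2}=1,\qquad U=\{\phi\ge t\}\supseteq A,\qquad K\lambda^{1-\alpha}\|\phi\|_\infty|U|=t .
$$
Let $U'$ consist of $U$ and of those $(y,s)\in\X$ for which some $(x,s)\in U$ has $c_{xy}\ge\lambda$. Let $S$ consist of $U'$ and the grid points directly below points of $U$. Since $|U|\le(C|A|/t)^{1/\beta}$ and $|S|\le(2+1/\lambda)|U|$,
\begin{equation}\label{eqsize}
 |S|\le C(M|A|)^{C}.
\end{equation}
Let $\rho'$ equal one on $S$ and $\rho$ elsewhere. In the network for $\rho'$, put $f=L^{-1}\mathbf 1_A$ and $R'=R_{\rho'}(A)$. We claim that
\begin{equation}\label{eqstatic}
 R'\le C\,\GG(A).
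\end{equation}

First, let $u=(x,s-h)$, where $(x,s)\in U$, and let $(y,s)\in U'$. Then
$$
 q\big(u,(x,s)\big)\ge c_1,\qquad q\big(u,(y,s)\big)\ge c_1c_{xy},\qquad q(u,\partial)\ge c_1c_{x\partial}.
$$
Indeed, the bars and exits touching the poles at $x$ and $y$ in $(s-h,s)$ have total intensity at most two, and adding $j$ of them changes $\ell$ by at most $j$. It suffices to ask that there be none, or just one bar between $x$ and $y$, or just one exit at $x$. With $f=0$ outside $\Lambda$, \eqref{eqform} now gives
\begin{equation}\label{eqinner}
 \sum_{(x,s)\in U}\ \sum_{y:\ (y,s)\in U'\text{ or }y\notin\Lambda}c_{xy}\big(f(x,s)-f(y,s)\big)^2\le CR' .
\end{equation}

Second, $L^{-1}$ has non-negative entries and a positive definite symmetric part. For $D\subseteq S$, the definition of $M$ thus yields
$$
 \sum_Df\le2\big(R_{\rho'}(D)R'\big)^{1/2}\le2(MR')^{1/2}|D|^{1-\beta/2}.
$$
If $0\le\psi\le t$ and $\sum\psi\le|A|$, we may apply this to the level sets of $\psi$, and find that
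\begin{equation}\label{eqouter}
 \sum_S\psi f\le2(MR')^{1/2}\int_0^t\big(|A|/r\big)^{1-\beta/2}\dd r\le\frac4\beta\,(R')^{1/2}.
\end{equation}

Now write $\phi=\phi_1+\min\{\phi,t\}$, and $\psi=-\Delta\min\{\phi,t\}$ on $\X$. A minimum of superharmonic functions is superharmonic, and $c_x\le1$, so $0\le\psi\le t$. Also $\sum\psi\le\sum_{(x,s)}c_{x\partial}\phi(x,s)=|A|$. We have
$$
 R'=\langle-\Delta\phi,f\mathbf 1_{U'}\rangle=\langle-\Delta\phi_1,f\mathbf 1_{U'}\rangle+\sum_{U'}\psi f .
$$
Sum the first term by parts. The function $\phi_1$ vanishes off $U$ and has Dirichlet energy at most $\GG(A)$. The edges that appear in \eqref{eqinner} therefore contribute at most $C(\GG(A)R')^{1/2}$. Every other edge touching $U$ has rate less than $\lambda$. These edges contribute $\sum_U\psi'f$, where
$$
 0\le\psi'\le K\lambda^{1-\alpha}\|\phi\|_\infty=t/|U|
$$
by \eqref{eqtail}. Applying \eqref{eqouter} to $\psi$ and $\psi'$, we obtain $R'\le C(\GG(A)R')^{1/2}+C(R')^{1/2}$. This proves \eqref{eqstatic}.

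\smallskip
{\em Removing these pins.}
Apply Lemma~\ref{lemthin} to $\rho(s)=\rho+(\rho'-\rho)e^{-s}$, which is constant on $A$. It gives both $\dot R\le2\eta R$ and $\dot R\le\eta|S|e^{-s}R^2$. Let $e^{s_0}=(|S|R')^2$. By the first bound, $R(s_0)\le R'(|S|R')^{4\eta}$. By the second,
$$
 \frac1{R_\rho(A)}\ge\frac1{R(s_0)}-\eta|S|e^{-s_0}\ge\frac1{2R(s_0)} .
$$
Together with \eqref{eqgreen}, \eqref{eqsize} and \eqref{eqstatic}, this proves \eqref{eqself}. \qed

\subsection{Improving the bound on returns}

\begin{lemma}\label{lemimprove}
Let $N=n^{d/2}$. Every admissible $\rho$ satisfies $\delta(\rho)\le CN^{-1+(C_1+2)\eta}$.
\end{lemma}

\noindent{\bf Proof.}
Choose $x$, $y$, $s$ and $r\in[0,T/2]$ such that $\delta_1=F((x,s),(y,s-r))$ satisfies $e^{-r/n}\delta_1\ge\delta(\rho)/2$. If $r>T/4$, then $\delta(\rho)\le2\exp(-T^\eta/4)$. If $\delta_1<1/N$, then $\delta(\rho)\le2/N$. We may therefore suppose that $r\le T/4$ and $\delta_1\ge1/N$.

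\smallskip
{\em A set with many returns and low resistance.}
Form random sets $A^+,A^-\subseteq\X$ as follows. For $t\in[n,2n]$, put each grid point $(x',s+t)$ in $A^+$ with probability $(N/n)p_{\nu t}(x,x')$. Put each grid point $(y',s-r-t)$ in $A^-$ with probability $(N/n)p_{\nu t}(y,y')$. The choices are independent, and these probabilities are at most $K/n$. Let $A=A^+\cup A^-$.

Since $r+4n\le T/2$, the two sets are disjoint, and the definition of $\delta(\rho)$ gives
\begin{equation}\label{equpper}
 F(a,b)\le2e^4\delta_1\qquad\text{for $a\in A^+$ and $b\in A^-$.}
\end{equation}
In the other direction, \eqref{eqmove} and its time reversal show that, for $t,t'\in[n,2n]$,
$$
 \delta_1\le C\sum_{x',y'\in\Lambda}p_{\nu t}(x,x')\,p_{\nu t'}(y,y')\,F\big((x',s+t),(y',s-r-t')\big).
$$
So $\sum_{a\in A^+,\,b\in A^-}F(a,b)$ has mean at least $N^2\delta_1/C$. Its second moment is at most $CN^4\delta_1^2$, by \eqref{equpper} and $\E|A|^4\le CN^4$. Next, \eqref{eqheat} gives
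$$
 \E\,\GG(A)\le CN+Cn(N/n)^2\int_{2n}^\infty t^{-d/2}\dd t\le CN .
$$
Lastly, let $D$ be the sum of $F(a,a')$ over distinct $a,a'$ that lie both in $A^+$ or both in $A^-$. We use \eqref{eqdirect} when $a'$ is higher than $a$, and $F(a,a')\le3\delta(\rho)$ otherwise. This gives
$$
 \E D\le Cn^2(N/n)^2n^{-d/2}+C\delta(\rho)N^2\le C\delta_1N^2 .
$$
By the Paley--Zygmund and Markov inequalities, we may fix a realization for which
\begin{equation}\label{eqset}
 |A|\le\GG(A)\le CN,\qquad D\le C\delta_1N^2,\qquad\sum_{a\in A^+,\,b\in A^-}F(a,b)\ge c_2\delta_1N^2 .
\end{equation}

Let $\kappa=c_3/(\delta_1N)$, with $c_3\le1$ to be chosen. Let $\rho'=\rho+(1-\rho)\kappa\mathbf 1_A$, and let $q'$ be its network. We will bound
$$
 \Theta=\sum_{a\in A^+,\,b\in A^-}\frac{q'(a,b)}{\rho'_a\rho'_b}
$$
from both sides.

\smallskip
{\em The lower bound.}
Before reweighting, the pins for $\rho'$ are those for $\rho$ together with independent \emph{new} pins of density $\kappa$ on $A$. Fix $a$ and $b$. In the configuration for $\rho$, consider the event that the strand from $a$ reaches $b$, and that no new pin $z\notin\{a,b\}$ lies on the way, or on a free loop avoiding $a$ and $b$. This event does not depend on the pins at $a$ and $b$. When it occurs, pinning $a$ and $b$ and adding the new pins gives $a^+=b$, and lowers $\ell$ by at most one. The normalizing constant for $\rho'$ is at most that for $\rho$. So $q'(a,b)/(\rho'_a\rho'_b)$ is at least half the probability of the event.

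Cut at $\{a,b,z\}$. A new pin at $z$ spoils the event only if $(a^\circ,z^\circ)$ equals $(z,b)$ or $(b,z)$. By Lemma~\ref{lemtwo},
$$
 \frac{q'(a,b)}{\rho'_a\rho'_b}\ge\frac12F(a,b)-C\kappa\sum_{z\in A\setminus\{a,b\}}\Big(F(a,z)F(z,b)+F(a,b)F(z,z)\Big).
$$
Here \eqref{equpper} applies to one of $F(a,z)$ and $F(z,b)$, and $F(z,z)\le2\delta_1$. Summing and using \eqref{eqset}, we find that, for a small constant $c_3$,
\begin{equation}\label{eqlow}
 \Theta\ge\tfrac12c_2\delta_1N^2-C\kappa\delta_1^2N^3\ge\tfrac14c_2\delta_1N^2 .
\end{equation}

\smallskip
{\em The upper bound.}
Follow the path $\rho(t)=\rho+(1-\rho)e^{-t}\mathbf 1_A$ until $e^{-t}=\kappa$. Write $R=R_{\rho(t)}(A)$ and $\Sigma=\sum_{a\in A}1/\rho_a(t)\le|A|e^t$. Lemma~\ref{lemres} gives $R(0)\le CN^{1+C_1\eta}$. By Lemma~\ref{lemthin} and \eqref{eqpi}, $\dot R\le(1+\eta)\dot\Sigma+2\eta R$. The function $Z=R-(1+\eta)\Sigma$ thus satisfies $\dot Z\le2\eta Z+3\eta|A|e^t$, and so
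$$
 R-\Sigma\le R(0)e^{2\eta t}+7\eta|A|e^t .
$$
At the end of the path, $R-\Sigma\ge\Theta$, by the first two terms of \eqref{eqneumann} and by \eqref{eqpi}. Since $1/\kappa=\delta_1N/c_3\le N/c_3$, we conclude that
$$
 \Theta\le CN^{1+(C_1+2)\eta}+C\eta\,\delta_1N^2 .
$$
For small $\eta$, comparison with \eqref{eqlow} gives $\delta_1\le CN^{-1+(C_1+2)\eta}$. As $\delta(\rho)\le2\delta_1$, the lemma is proved. \qed

\subsection{Establishing the main results}\label{secmain}

\mbox{}

\smallskip
\noindent{\bf Proof of Proposition~\ref{propone}.}
Since $d>2$, we may choose $\eta$ so small, and then $T_0$ so high, that for $T\ge T_0$ the bound in Lemma~\ref{lemimprove} is at most
$$
 \delta_0=\min\big\{(2n)^{-1},\,T^{-d/2+\epsilon}\big\}.
$$
Let $\delta^*(\rho_*)$ be the maximum of $\delta$ on $[\rho_*,1]^\X$. It is continuous on $[0,1]$, because $\PR_\rho$ is continuous in total variation. Also $\delta^*(1)=0$: if every grid point is a pin, no strand lasts as long as $T/2$. We have shown that, for $\rho_*>0$,
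$$
 \delta^*(\rho_*)\le1/n\quad\text{implies}\quad\delta^*(\rho_*)\le\delta_0 .
$$
By continuity, $\delta^*(0)\le\delta_0$. Finally, the loop through $z=(x,0)$ is free with $\PR_0$-probability $F_0(z,z)\le\delta^*(0)$. \qed

\medskip
\noindent{\bf Proof of Theorem~\ref{thmone}.}
Take $\theta=1$, and identify exits with the joints of bars that leave $\Lambda$. The loop through $(x,0)$ is free exactly when the cyclic-time random walk on $V$ from $x$ stays in $\Lambda$ for ever. As $\Lambda\uparrow V$, these events increase, up to a null set, to the event that the cycle of $x$ is finite. The stated bound follows from Proposition~\ref{propone}.

Since $\delta_0<1$, infinite cycles exist with positive probability. Adding or deleting a bar multiplies $\sigma_T$ by a transposition, which does not affect whether an infinite cycle exists. Kolmogorov's zero--one law completes the proof. \qed

\medskip
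\noindent{\bf Proof of Theorem~\ref{thmtwo}.}
We use T\'oth's representation \cite{toth}. Let $U_{xy}=2\mathbf S_x\cdot\mathbf S_y+\frac12$, which exchanges the spins at $x$ and $y$, and let $P_x=S^3_x+\frac12$, which projects onto spin up. Up to an additive constant,
$$
 H_\Lambda=\sum_{\{x,y\}\subseteq\Lambda}c_{xy}(1-U_{xy})+\sum_{x\in\Lambda}c_{x\partial}(1-P_x).
$$
So $e^{-TH_\Lambda}$ is proportional to the Poisson mean of the ordered product of $U_{xy}$ over bars and $P_x$ over exits. The trace of this product counts the ways to give each loop a spin, up being forced on any loop with an exit. It equals $2^\ell$. On a free loop, the two values of $S^3_x$ cancel. The magnetization at $x$ is therefore half the $\PR_0$-probability, for $\theta=2$, that the loop through $(x,0)$ is not free. Now apply Proposition~\ref{propone}. \qed

\appendix
\section{The proof of Lemma~\ref{lemnc}}\label{appnc}

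We include the two arguments in the form that we need. The first is Klippel's entropy argument \cite[Lemma 2.1]{klippel}. The second is the stable polynomial argument of \cite{openai}, which rests on \cite{bbl}.

\medskip
\noindent{\bf Proof for $\theta=1$.}
After adding a constant, we may take $w>0$. Let $\PR'$ be $\PR$ tilted by $w(\sigma a)w(\sigma b)$. Let $\mathsf h$ be its relative entropy with respect to $\PR$, and let $\mathsf h_a$ and $\mathsf h_b$ be the relative entropies of the paths from $a$ and from $b$. Then
$$
 \log\E\big[w(\sigma a)w(\sigma b)\big]=\E'\log w(\sigma a)+\E'\log w(\sigma b)-\mathsf h,
$$
while $\log\E w(\sigma a)\ge\E'\log w(\sigma a)-\mathsf h_a$, and likewise for $b$. It suffices to show that $\mathsf h_a+\mathsf h_b\le\mathsf h$.

Let $\mathcal H$ range over the initial segments of the path from $b$ that end on first arrival at some switch $i=i(\mathcal H)$. Write $\mathsf d(\cdot)$ for the relative entropy of the state of $i$ under $\PR'$, given the indicated information, with respect to its law under $\PR$. Apply the chain rule to the path from $b$ alone, and then to the path from $a$ followed by the path from $b$. This gives
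$$
 \mathsf h_b=\sum_{\mathcal H}\PR'(\mathcal H)\,\mathsf d(\mathcal H),\qquad
 \mathsf h\ge\mathsf h_a+\sum_{\mathcal H}\E'\Big[\mathbf 1_{\mathcal H}\mathbf 1_{B^c}\,\mathsf d\big(\mathcal H,\text{path from }a\big)\Big],
$$
where $B$ is the event that the path from $a$ visits $i$.

The event $\mathcal H\cap B$ does not depend on the state of $i$. On this event, changing that state exchanges $\sigma a$ and $\sigma b$, and so preserves the tilt. Hence $\mathsf d(\mathcal H\cap B)=0$. By convexity of relative entropy, each term of the first sum is at most the corresponding term of the second. \qed

\medskip
\noindent{\bf Proof for $\theta=2$.}
A polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane. Products, derivatives in non-negative directions, and substitution of real values preserve stability, unless the result is identically zero \cite{bbl}.

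Give each input a variable $x$ and each output a variable $y$. To a switch that is crossed with probability $p$, attach
$$
 (1-p)(x_1+y_1)(x_2+y_2)+p\,(x_1+y_2)(x_2+y_1).
$$
This is stable. Indeed, for $0<p<1$, a zero would make the cross-ratio of $x_1,x_2,-y_1,-y_2$ negative. These points would then lie on a circle or line, with the first pair separating the second. That is impossible, since the two pairs lie in opposite half-planes.

Multiply these polynomials, with a factor $x+y$ for each wire that runs directly from a source to a target. For each wire from an output $j$ to an input $i$, apply $\partial_{x_i}+\partial_{y_j}$ and set $x_i=y_j=0$. This operation sends $(x_k+y_j)(x_i+y_l)$ to $x_k+y_l$, and it sends $x_i+y_j$ to $2$. It thus concatenates paths and gives weight two to closed loops. Hence $\E\prod_u(x_u+y_{\sigma u})$ is stable, where $u$ ranges over the sources.

Differentiate in $x_u$ for each $u\notin\{a,b\}$, and set $y=w$. We find that
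$$
 \big(x_a+\E w(\sigma a)\big)\big(x_b+\E w(\sigma b)\big)+\Cov\big(w(\sigma a),w(\sigma b)\big)
$$
is stable. If the covariance were $r^2$ with $r>0$, then setting both brackets equal to $\mathrm{i}r$ would give a zero. \qed

\end{document}
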